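# Asymptotic Normality of High-Dimensional Regression M-Estimates without Convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study regression M-estimates when the number of covariates is proportional to the sample size and the loss need be neither convex nor smooth. This class contains the redescending M-, S- and MM-estimators. We prove that every coordinate of the global minimizer is asymptotically normal after division by one scale, which can be estimated from the data. The covariates of interest have independent entries with two moments, and arbitrary fixed covariates may be added. For symmetric unimodal errors and no added covariates, normality holds conditionally on the design and extends to linear contrasts. An example shows that without unimodality a few coordinates can be inconsistent. The proof rests on two properties of nonconvex regression: its near-minimizers have subexponential entropy, and its optimal value obeys an Anderson inequality.

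## 1 Introduction

Consider the linear model
$$y=X\beta^*+Z\gamma^*+\epsilon ,$$
where $X\in\mathbb R^{n\times p}$ contains the covariates of interest and $Z\in\mathbb R^{n\times q}$ contains further covariates, such as an intercept or fixed effects. Given a loss $\rho$ and a scale $\hat s$, an M-estimate minimizes
$$\frac1n\sum_{i=1}^n\rho\Big(\frac{y_i-x_i^T\beta-z_i^T\gamma}{\hat s}\Big).\tag{1}$$
Inference on $\beta_j^*$ requires the distribution of $\hat\beta_j$. The theory for $p/n\to0$ goes back to Huber (1973). In the moderate regime $p/n\to\kappa>0$, convex losses were analyzed by El Karoui et al. (2013), Donoho and Montanari (2016) and El Karoui (2018).

Lei, Bickel and El Karoui (2018) proved coordinate-wise normality for a fixed design, under conditions that they verify for typical realizations of random matrices. Their loss is smooth and strongly convex, and their errors have light tails. They leave open the removal of these restrictions and the estimation of the variance.

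Many of the main tools of robust regression are not convex at all. Examples are Tukey's bisquare, the Student $t$ likelihood, least trimmed squares (Rousseeuw, 1984), S-estimators (Rousseeuw and Yohai, 1984) and MM-estimators (Yohai, 1987). For a Gaussian design, rotation invariance gives their normality up to scale. To our knowledge, no distributional result was available for non-Gaussian designs with independent entries in the moderate regime.

### 1.1 What Changes When the Loss Is Not Convex

First, the objective has no curvature bound. Distant points may be almost optimal, and deleting one observation may move the minimizer from one to another. Leave-one-out expansions and second-order Poincaré inequalities then give no control.

Second, Lindeberg's method compares optimal values. To compare minimizers, one must show that atypical vectors are worse than the optimum by a fixed margin. This margin has usually come from strong convexity.

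Third, comparison with a Gaussian design can fail. The estimation error may have coordinates of order one, which are sensitive to the law of the design entries. Section 3.3 gives an example.

### 1.2 Contributions

**Theorem (informal version of Theorems 3.1 and 3.2).** *Let $X$ have i.i.d. standardized entries and let $\rho$ be a Lipschitz loss, convex or not. Under a condition that rules out breakdown, there is a scale $\hat r$ of order one such that*
$$\sqrt p\,(\hat\beta_j-\beta_j^*)/\hat r\ \Rightarrow\ N(0,1).$$
*If $Z$ is absent, the errors are symmetric and unimodal, and $\rho(t)$ increases with $|t|$, the same holds with $X$ fixed at a typical realization.*

A consistent standard error follows. We make no assumption of uniqueness, local convexity, replica symmetry or delocalization.

### 1.3 Outline

Section 2 describes related work. Section 3 states the results, and Section 4 sketches their proofs. Complete proofs are in Appendices A and B.

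## 2 Background

Recent central limit theorems in the moderate regime all use convexity. Bellec, Shen and Zhang (2022) treat Huber-type losses with a strongly convex penalty and a Gaussian design. Han and Shen (2023) prove universality of regularized convex estimators. Louart (2026) allows dependent covariates, with a smooth and strongly convex loss.

For nonconvex losses, Montanari and Saeed (2022) prove universality of the optimal value over constraint sets on which the linear predictors are approximately Gaussian. Their conclusions about minimizers need further hypotheses. Vilucchio et al. (2025) treat Gaussian designs under a replica stability condition.

We borrow several ideas:

- Lindeberg's method for a soft minimum follows Chatterjee (2006) and Korada and Montanari (2011).
- Locating a minimizer through constrained optimal values follows Miolane and Montanari (2021) and Han and Shen (2023).
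- Large and small coordinates are separated in a related way by Sawhney and Sellke (2024).
- Lemma B.3 adapts the uniform concentration argument of Subag (2024).
- Calibration by artificial covariates goes back at least to Wu, Boos and Stefanski (2007).

## 3 Main Results

### 3.1 Notation

Throughout, $p/n\to\kappa>0$ and $(p+q)/n\to\bar\kappa<1$. The matrix $Z$ is deterministic and otherwise arbitrary, and $q=0$ is allowed. "W.h.p." means with probability tending to one. We write $d_K$ for Kolmogorov distance and $W_1,W_2$ for Wasserstein distances.

An *M-estimate* is any $(\hat\beta,\hat\gamma)$ at which (1) is within $o_p(1)$ of its infimum. The scale $\hat s$ may depend on the data. Put
$$\Delta=\hat\beta-\beta^*,\qquad F_s(r)=\frac1n\sum_i\rho(r_i/s),\qquad \tau=n^{-2/5}.$$
Split any $v\in\mathbb R^p$ as $v^\sharp+v^\flat$, where $v^\sharp$ keeps the coordinates with $|v_j|>\tau$. The scale in our theorems is
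$$\hat r=\|\Delta^\flat\|.$$
For $J\subset\{1,\dots,p\}$, let $\mu_J(v)$ be the empirical distribution of $(\sqrt p\,v_j)_{j\in J}$.

### 3.2 Assumptions and Main Theorems

**A1.** The entries of $X$ are independent, with mean 0 and variance 1. The columns fall into a fixed number of groups, each of size at least a constant times $n$. The entries in a group share one law, which does not depend on $n$.

**A2.** The loss is Lipschitz, $\rho(0)=0$, and $\rho(t)>0$ for $t\ne0$. Moreover $|t\rho'(t)|\le C(1+\rho(t))$ almost everywhere, and $\rho_\infty:=\liminf_{|t|\to\infty}\rho(t)>0$. If $\rho_\infty<\infty$, the laws in A1 have no atoms.

**A3.** The errors are i.i.d. from a fixed law without atoms, independently of $X$. There are constants $0<s_0\le s_1<\infty$ and $L<(1-\bar\kappa)\rho_\infty$ such that, w.h.p., $\hat s\in[s_0,s_1]$ and the attained value of (1) is at most $L$.

**A4.** The errors have a density with finite Fisher information for location. The rule $\hat\beta$, which may be randomized, is equivariant under $y\mapsto y+Xb$ and under permutations and sign changes of the columns of $X$.

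**Theorem 3.1.** *Assume A1–A3. There is a constant $R$ with $\|\Delta\|\le R$ w.h.p. For any deterministic sets $J$ with $\liminf|J|/n>0$,*
$$W_1\big(\mu_J(\Delta),N(0,\hat r^2)\big)\to0\quad\text{in probability}.\tag{2}$$
*If A4 also holds, then $1/\hat r=O_p(1)$ and*
$$\max_{j\le p}\ d_K\big(\mathcal L(\sqrt p\,\Delta_j/\hat r),\,N(0,1)\big)\to0.\tag{3}$$

The law in (3) is over both $X$ and $\epsilon$. To hold $X$ fixed we add a shape condition.

**A5.** We have $q=0$ and $\mathbb E\rho(\epsilon_1)<\infty$. The error density is even and strictly decreasing on $(0,\infty)$. The loss is even. For some $t_*\in(0,\infty]$, it is constant on $[t_*,\infty)$ and $\rho'$ has a positive lower bound on each compact subset of $(0,t_*)$.

**Theorem 3.2.** *Assume A1–A5.*

*(i) $\|\Delta^\sharp\|\to0$ in probability. In particular, $\|\Delta\|_\infty=o_p(1)$ and $\hat r=\|\Delta\|+o_p(1)$.*

*(ii) Let $a=a_n$ be deterministic unit vectors supported on one group. Suppose that $\sum_ja_j$ is bounded or that the law of that group is symmetric. Then*
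$$d_K\Big(\mathcal L\big(\sqrt p\,a^T\Delta/\|\Delta\|\ \big|\ X\big),\,N(0,1)\Big)\to0\quad\text{in probability}.$$

*(iii) Suppose $\hat s=1$. Let $G$ be a standard Gaussian design and set $e_n(r)=\mathbb E\min_{\|v\|=r}F_1(\epsilon-Gv)$. Then $e_n(\|\Delta\|)\le e_n(r)+o_p(1)$ for each fixed $r\ge0$. Consequently, if some $r_*$ satisfies $\liminf_n(e_n(r)-e_n(r_*))>0$ for all $r\ne r_*$, then $\|\Delta\|\to r_*$ in probability, whatever the laws of the entries.*

For inference, append $\lfloor\theta n\rfloor$ independent standard Gaussian columns to the design before fitting, with $\theta>0$ as small as desired. They form a group $J_0$ with zero coefficients and are counted in $p$. Define
$$\hat\sigma=\sqrt{\pi/2}\ |J_0|^{-1}\sum_{j\in J_0}|\hat\beta_j|.$$

**Corollary 3.3.** *Assume A1–A4 for the enlarged design. Each interval $\hat\beta_j\pm z_{1-\alpha/2}\hat\sigma$ has coverage tending to $1-\alpha$, and the fraction of coefficients covered tends to $1-\alpha$ in probability. Under A5, the coverage of each interval conditionally on $X$ also tends to $1-\alpha$ in probability.*

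#### Discussion of the assumptions

An i.i.d. design is the case of one group in A1. Further groups accommodate the artificial columns.

The bound on $L$ in A3 excludes breakdown. With a loss bounded by $\rho_\infty$, interpolating any $p+q$ observations already gives a value of at most about $(1-\bar\kappa)\rho_\infty$. Assumption A3 says that the estimate does better than this. For $\hat s=1$ it holds whenever $\mathbb E\rho(\epsilon_1)<(1-\bar\kappa)\rho_\infty$.

The equivariance in A4 concerns the scale and the choice among minimizers. It can be enforced by applying a rule to the least squares residuals, after a random signed permutation of the columns.

### 3.3 Examples

**Unbounded losses.** The Huber, absolute and quantile losses satisfy A2 and A3 when $\mathbb E|\epsilon_1|<\infty$. The Student loss $\log(1+t^2/\nu)$ needs only $\mathbb E\log(1+|\epsilon_1|)<\infty$. Discrete designs are allowed in these cases.

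**S- and MM-estimators.** Let $\rho$ be the bisquare loss with supremum 1, and fix $b\in(0,1-\bar\kappa)$. The S-estimate minimizes the solution $s$ of $F_s(y-X\beta-Z\gamma)=b$. If $\hat s$ is the minimal scale, the S-estimate minimizes (1), with value $b$.

The law of large numbers at the true parameter bounds $\hat s$ above. By Lemma A.2, for each $c>0$ there is $\eta>0$ such that w.h.p. every fit leaves $(1-\bar\kappa-c)n$ residuals above $\eta$ in modulus. This bounds $\hat s$ below, so A3 holds with no moment condition on the errors. It also holds for the global MM-estimate, which uses the same $\hat s$ and a smaller loss with the same supremum. Remark A.8 covers least trimmed squares.

**Correlated covariates.** Let the design be $W\Sigma^{1/2}$, where $W$ has symmetric i.i.d. entries and $\Sigma$ is any positive definite matrix. For an affine equivariant rule, Theorem 3.2(ii) applied to $W$ gives conditional normality of every contrast.

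#### A counterexample

Theorem 3.2(i) fails without unimodality. Take $q=0$, $\hat s=1$, and the bisquare loss that equals 1 outside $[-0.01,0.01]$. Let the design entries be random signs. Let the errors equal $-1,0,1$ with probabilities $0.45,0.1,0.45$. Add very small Gaussian noise to both, and standardize the design.

The risk $Q(v)=\mathbb E\rho(\epsilon_1-x_1^Tv)$ is about $0.55$ at a coordinate vector. On the other hand, $Q(v)\ge0.8$ whenever $\|v\|_\infty\le t$, for a small constant $t$. This follows from Chebyshev's inequality if $\|v\|\le0.1$ and from the Berry–Esseen theorem otherwise.

Slabs have VC dimension $O(p)$, so the empirical risk is uniformly within $C\sqrt\kappa+o_p(1)$ of $Q$. For small $\kappa$, therefore, $\|\Delta\|_\infty>t$ w.h.p. Rotation invariance rules this out for a Gaussian design. Theorem 3.1 still applies, so normality of each coordinate survives even when Gaussian universality fails.

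### 3.4 Comments

The theorems concern approximate global minimizers and say nothing about computing them. They give no rate of convergence. We do not prove that the optimal radius in Theorem 3.2(iii) is unique, and Corollary 3.3 does not need this.

Theorem 3.2(ii) applies to each coordinate, hence to all but $o(p)$ coordinates of a typical design. For their strongly convex losses, Lei, Bickel and El Karoui (2018) obtain more: a total variation bound for all coordinates at once.

## 4 Proof Sketch

For a Gaussian design, the set of near-minimizers has a rotation-invariant law. A uniformly rotated vector has a nearly Gaussian empirical distribution, except with exponentially small probability. So if the set can be covered by subexponentially many small balls, all its points are nearly Gaussian.

Suppose instead that it contains exponentially many separated points. Remove a small block of rows and draw them afresh. There are so many candidates that one of them fits the new rows almost perfectly (Lemma A.5). That candidate beats the optimal value by a fixed amount, which contradicts concentration of the optimal value. This proves the entropy bound (Proposition A.6).

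It follows that non-Gaussian vectors are suboptimal by a fixed margin. This is a statement about optimal values, so Lindeberg's method carries it to other designs. The few large coordinates are kept as an offset.

For Theorem 3.2, we show that shifting the errors by any spread-out vector strictly increases the optimal value (Lemma B.2). Weak monotonicity comes from ultrametricity, and strictness comes from shrinking the fit. Large coordinates would create such a shift. So would any direction that the design favors regardless of the errors. Hence estimates from two independent error vectors are nearly orthogonal, and this gives normality for a fixed design.

## 5 Conclusion

Coordinate-wise normality in the moderate $p/n$ regime does not depend on convexity or smoothness of the loss. An entropy bound takes the place of curvature and yields confidence intervals for the standard high-breakdown estimators. Rates of convergence, and structured designs such as partial Hadamard matrices, remain open for nonconvex losses.

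# APPENDIX

## A Proof of Theorem 3.1

### A.1 Notation

Let $G$ be an $n\times p$ standard Gaussian matrix independent of everything else. W.h.p., $\|G\|_{\rm op}\le3\sqrt n$.

For an array $h$ with $n$ rows, $|h|_n$ is the sum of the moduli of its entries, divided by $n$. A function $\Psi$ is *admissible* if $|\Psi(h)-\Psi(h')|\le|h-h'|_n$. After multiplying $\rho$ by a constant, every $F_s$ with $s\ge s_0$ is admissible. Our statements about deterministic admissible functions are uniform in the function, so they may be applied conditionally.

Let $\mathcal S_R=\{b:\|b\|\le R,\ b=b^\sharp\}$. Its members have at most $R^2n^{4/5}$ nonzero coordinates. Hence $\mathcal S_R$ splits into $e^{o(n)}$ *cells* of diameter at most $1/n$, on each of which the support is constant.

For $v\in\mathbb R^{p\times2}$, the norm is the Frobenius norm, $v^\sharp$ keeps the rows with an entry of modulus above $\tau$, and $\mu_J(v)$ is the empirical law of the rows of $\sqrt p\,v$ in $J$.

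### A.2 Comparison with a Partly Gaussian Design

**Proposition A.1.** *(a) W.h.p., $\sup_{\|v\|\le1}|Xv|_n\le C$.*

*(b) Let $k\in\{1,2\}$, let $\Psi$ be admissible on $\mathbb R^{n\times k}$, and let $B$ be a nonempty deterministic subset of the ball of fixed radius $R$ in $\mathbb R^{p\times k}$. Then*
$$\inf_{v\in B}\Psi(Xv)-\inf_{v\in B}\Psi(Xv^\sharp+Gv^\flat)\to0\quad\text{in probability}.$$

*Proof.* Truncate the entries at $\log n$ and standardize them, obtaining $X'$. The entries of $X-X'$ are independent and centered, with variances at most some $\sigma_n^2\to0$. Symmetrization and contraction give
$$\mathbb E\sup_{\|v\|\le1}|(X-X')v|_n\le\sigma_n\big(1+4\sqrt{p/n}\big)\to0 .$$
So we may replace $X$ by $X'$. A matrix with independent standardized entries bounded by $C\log n$ has operator norm $O(\sqrt n)$, w.h.p. and in expectation (Bandeira and van Handel, 2016). This proves (a).

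Clipping the arguments of $\Psi$ to $[-M,M]$ changes both infima by at most $C/M$, w.h.p. We may therefore assume that changing one row of the argument changes $\Psi$ by at most $4M/n$.

Split $B$ according to the cell of $v^\sharp$. Within a cell, replace $v^\sharp$ by a representative $b$, and let $V$ be the set of the corresponding $v^\flat$. By the bounded differences inequality applied to rows,
$$\inf_{v\in V}\Psi(Xb+Xv)\quad\text{and}\quad\inf_{v\in V}\Psi(Xb+Gv)$$
deviate from their means by a fixed amount with probability at most $e^{-cn}$. As there are $e^{o(n)}$ cells, it suffices to compare these means uniformly.

Condition on the columns in the support of $b$, where the members of $V$ vanish, and absorb $Xb$ into $\Psi$. Replace $\Psi$ by $\tilde\Psi(h)=\mathbb E\Psi(h+\eta\xi)$ with $\xi$ standard Gaussian. Replace $V$ by an $\eta$-net $V_\eta\subset V$ of size at most $e^{C_\eta n}$. These steps change the means by $O(\eta)$. The partial derivatives of $n\tilde\Psi$ of orders one to three are bounded by $C_\eta$.

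The soft minimum
$$-\frac1{\lambda n}\log\sum_{v\in V_\eta}e^{-\lambda n\tilde\Psi(Xv)}$$
is within $C_\eta/\lambda$ of the minimum. Its third derivative in any entry $X_{ij}$ is at most $C_{\eta,\lambda}\tau^3/n$. Replace the entries by Gaussians one at a time and use Taylor's formula. The first two moments match, so the mean changes by at most $C_{\eta,\lambda}\,p\tau^3\log n\to0$. Let $n\to\infty$, then $\lambda\to\infty$, then $\eta\to0$. ∎

### A.3 Counting Residuals

**Lemma A.2.** *Let $\xi_1,\dots,\xi_n$ be independent, with $\sup_t\mathbb P(|\xi_i-t|\le\eta)\le Q\le1$. Let $V$ be a subspace of dimension at most $d$. The probability that some $w\in V$ has $|\xi_i-w_i|\le\eta$ for at least $d+l$ indices is at most $4^nQ^l$.*

*Proof.* Let $S$ be a set of $d+l$ such indices. The polytope $\{w_S:w\in V,\ \|\xi_S-w_S\|_\infty\le\eta\}$ is nonempty, so it has a vertex. The vertex is determined by at most $d$ equations $w_i=\xi_i\pm\eta$. There are at most $4^n$ choices of $S$, the equations and their signs. Given the $\xi_i$ in the equations, at least $l$ other coordinates must fall in prescribed intervals of length $2\eta$. ∎

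**Lemma A.3.** *Let $V\subset\mathbb R^n$ be a deterministic subspace of dimension at most $q+1$, and put*
$$N_\eta(h)=\min_{w\in V}\frac1n\#\{i:|h_i-w_i|>\eta\}.$$
*(a) For some $\eta>0$, w.h.p. $N_\eta(Xu)\ge\eta$ for all unit vectors $u$.*

*(b) If the entry laws have no atoms, then for each $c>0$ there is $\eta>0$ such that w.h.p. $N_\eta(Xu)\ge1-\bar\kappa-c$ for all unit vectors $u$.*

*Proof.* Let $\Theta_\eta(h)=\inf_{w\in V}n^{-1}\sum_i\min(|h_i-w_i|/\eta,1)$. It is nonincreasing in $\eta$, the function $\eta\Theta_\eta$ is admissible, and $N_\eta\le\Theta_\eta\le N_{t\eta}+t$ for $t>0$. By Proposition A.1, it suffices to bound $\Theta_\eta(Xb+Gv)$ below for $b\in\mathcal S_1$ and $\|b\|^2+\|v\|^2=1$. We need only one $b$ from each cell. Let $c_0\le1/2$ be a small constant.

*Case $\|v\|<c_0$.* Here $\|b\|\ge1/2$. Suppose first that there are no atoms. Then $\sup_t\mathbb P(|x_i^Tb-t|\le\eta_1)\to0$ as $\eta_1\to0$, uniformly in $b$. Indeed, Lindeberg's theorem applies when $\|b\|_\infty$ is small, and otherwise we condition on all entries except the one with the largest coefficient. For small $\eta_1$, Lemma A.2 and a union bound give $\Theta_{\eta_1}(Xb)\ge1-\bar\kappa-o(1)$ for all these $b$, w.h.p.

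For general laws, add $k$ independent copies of $Xb$. For large fixed $k$, Lindeberg's theorem and Lemma A.2 show that $\Theta_1$ of the sum has mean at least $(1-\bar\kappa)/2$. Since $\Theta_1$ is subadditive, $\mathbb E\Theta_1(Xb)\ge(1-\bar\kappa)/(2k)$. Bounded differences give half this bound for all $b$ simultaneously, w.h.p. Set $\eta_1=1$ in this situation.

Adding $Gv$ changes $\Theta_{\eta_1}$ by at most $3c_0/\eta_1$. Fix $c_0$ to make this as small as required.

*Case $\|v\|\ge c_0$.* Apply Lemma A.2 with $Q=\eta/c_0$ and $l=p+\lceil cn\rceil$ to each $b$ and each $v$ in a $c\eta$-net. The total failure probability is at most
$$e^{o(n)}\,(3/(c\eta))^p\,4^n\,(\eta/c_0)^{p+cn},$$
which tends to zero for small $\eta\le\eta_1$. Passing from the net to all $v$ costs $3c$. Thus $\Theta_\eta\ge1-\bar\kappa-5c$ w.h.p., where $c$ is arbitrary. ∎

Fix $L'$ with $L<L'<(1-\bar\kappa)\rho_\infty$.

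**Lemma A.4.** *(a) There is $R$ with $\|\Delta\|\le R$ w.h.p.*

*(b) There are $c_*,\eta_*,M_*>0$ such that w.h.p. the following holds for all $s\in[s_0,s_1]$, $b\in\mathcal S_R$, $v$ and $\gamma$. If $r=\epsilon-Xb-Gv-Z\gamma$ has $F_s(r)\le L'$, then at least $c_*n$ entries of $r/s$ have modulus in $[\eta_*,M_*]$.*

*Proof.* (a) W.h.p., the fraction of fitted residuals above $M$ in modulus is at most $L/\inf_{|t|>M/s_1}\rho(t)$. Condition on $\epsilon$ and let $V$ be spanned by $\epsilon$ and the columns of $Z$. If $\|\Delta\|>M/\eta$, that fraction is at least $N_\eta(X\Delta/\|\Delta\|)$. For large $M$ this contradicts Lemma A.3(a) if $\rho_\infty=\infty$, and Lemma A.3(b) otherwise.

(b) Choose $c_*$ and $M_*$ with $(1-\bar\kappa-3c_*)\inf_{|t|>M_*}\rho(t)>L'$. Fewer than $(1-\bar\kappa-3c_*)n$ entries of $r/s$ then exceed $M_*$ in modulus. Apply Lemma A.2 to $\epsilon$, given $(X,G)$, with a union bound over the supports of $b$. For small $\eta_*$, w.h.p. every such $r$ has at most $(\bar\kappa+2c_*)n$ entries of modulus below $\eta_*s_1$. ∎

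### A.4 The Entropy of Near-Minimizers

**Lemma A.5.** *For all $\eta,R>0$ there is $K$ with the following property. Let $S$ be an $\eta$-separated subset of the ball of radius $R$ in $\mathbb R^p$, with $|S|\ge e^{Km}$. Let $y\in\mathbb R^m$ have $\|y\|\le R\sqrt m$, and let $\Gamma$ be an $m\times p$ standard Gaussian matrix. As $m\to\infty$, uniformly in $p$, $S$ and $y$,*
$$\mathbb P\Big(\min_{v\in S}\|\Gamma v-y\|\le\eta\sqrt m\Big)\to1 .$$

*Proof.* *Step 1: a measure with small overlaps.* Let $\mu$ be uniform on $S$, and let $D$ be a large constant. Let $\theta_*$ maximize
$$\log\int e^{\theta^Tv}d\mu(v)-\frac{\|\theta\|^2}{2Dm}.$$
Let $\nu$ be the probability measure proportional to $e^{\theta_*^Tv}\mu$, and let $\bar v$ be its mean. Stationarity gives $\theta_*=Dm\bar v$. Maximality then gives
$$\int e^{\theta^T(v-\bar v)}d\nu(v)\le e^{\|\theta\|^2/(2Dm)}\quad\text{for all }\theta.\tag{4}$$
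Since $\|\theta_*\|\le DmR$, the choice $K=2DR^2+1$ makes every atom of $\nu$ at most $e^{-m}$.

Take a unit vector $w$ whose span contains $\bar v$, and write $v-\bar v=t_vw+u_v$ with $u_v\perp w$. At most one point of $S$ is at distance less than $\eta/2$ from $\bar v$. Also $\int t_v^2\,d\nu\le1/(Dm)$, by (4). Hence, for large $m$, the set
$$S'=\{v\in S:\ |t_v|\le\eta/4,\ \eta/4\le\|u_v\|\le2R\}$$
has $\nu(S')\ge1/2$. Let $\nu'$ be $\nu$ conditioned on $S'$.

Condition on $\Gamma w$, which is independent of all the $\Gamma u_v$ and has norm at most $2\sqrt m$ w.h.p. Then $y'=y-\Gamma\bar v$ has norm at most $3R\sqrt m$. It suffices to show that w.h.p.
$$d:=\min_{v\in S'}\|\Gamma u_v-y'\|\le\eta\sqrt m/2 .$$

*Step 2: second moment.* Put $k_v=\exp(-\|\Gamma u_v-y'\|^2/(2\sigma^2))$. A Gaussian integral gives
$$\mathbb Ek_v\ge e^{-m\omega},\qquad \omega=\tfrac12\log(1+4R^2/\sigma^2)+72R^2/\eta^2 .$$
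Fix $\sigma$ so small that $2\sigma^2(\omega+1)\le\eta^2/64$. The variable $W=\int k_v/\mathbb Ek_v\,d\nu'(v)$ has mean one, and $W\ge1/2$ implies $d\le\eta\sqrt m/8$.

Up to the factor $(2\pi\sigma^2)^m$, $\mathbb Ek_vk_{v'}$ is the density at $(y',y')$ of $(\Gamma u_v+\sigma\xi,\Gamma u_{v'}+\sigma\xi')$, where $\xi,\xi'$ are independent standard Gaussian vectors. Move the cross-covariance $u_v^Tu_{v'}$ linearly to zero. The covariance matrix stays above $\sigma^2I$ along the way, so differentiating the log density gives
$$\frac{\mathbb Ek_vk_{v'}}{\mathbb Ek_v\,\mathbb Ek_{v'}}\le\exp\big(C_1m|u_v^Tu_{v'}|\big),\qquad C_1=C_1(\sigma,R).$$
Since $u_v^Tu_{v'}=u_v^T(v'-\bar v)$, (4) yields $\mathbb EW^2\le8\exp(2C_1^2R^2m/D)$. By the Paley–Zygmund inequality,
$$\mathbb P(d\le\eta\sqrt m/8)\ge\tfrac1{32}\exp(-2C_1^2R^2m/D).$$

*Step 3: concentration.* The variable $d$ is a $2R$-Lipschitz function of $\Gamma$. Gaussian concentration and the last display give
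$$\mathbb Ed\le\eta\sqrt m/8+4C_1R^2\sqrt{m/D}+O(1).$$
The constant $C_1$ does not depend on $D$. So $\mathbb Ed\le\eta\sqrt m/4$ for large $D$ and $m$, and Gaussian concentration finishes the proof. ∎

Call $\Psi$ *$(c,M)$-improvable at $h$* if there are a set $A$ of at least $cn$ indices and a vector $d\in[-M,M]^n$ such that
$$\Psi(h+d\,1_I)\le\Psi(h)-c|I|/n\quad\text{for all }I\subset A .$$

**Proposition A.6.** *Given $c,M,R,\eta,a>0$, there is $\delta>0$ such that for every admissible $\Psi$, w.h.p. the set*
$$\mathcal N=\Big\{v:\ \|v\|\le R,\ \ \Psi(Gv)\le\min_{\|u\|\le R}\Psi(Gu)+\delta,\ \ \Psi\text{ is }(c,M)\text{-improvable at }Gv\Big\}$$
*is covered by $e^{an}$ balls of radius $\eta$ with centers of norm at most $R$.*

*Proof.* We may assume $c\le1$ and $\eta\le c^2/32$. The minimum is an $R/\sqrt n$-Lipschitz function of $G$, so it equals its mean $\bar m$ up to $o_p(1)$. Split the rows into $k$ blocks of nearly equal size, and put $\delta=c^2/(16k)$. Moving the argument of $\Psi$ on a block $I$ by $\eta\sqrt{|I|}$ in Euclidean norm changes $\Psi$ by at most $2\eta/k\le\delta$.

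Let $R'=M+R\sqrt{18/c}$. For each block $I$, fix an $\eta\sqrt{|I|}$-net $\mathcal Y_I$ of the ball of radius $R'\sqrt{|I|}$ in $\mathbb R^I$, of size at most $(1+2R'/\eta)^{|I|}$. For $y\in\mathcal Y_I$ define
$$\mathcal N_{I,y}=\{v:\|v\|\le R,\ \Psi(G_{I^c}v,\,y)\le\bar m-5\delta\}.$$
Here $y$ occupies the coordinates in $I$. These sets depend only on the rows outside $I$.

W.h.p. they cover $\mathcal N$. Take $v\in\mathcal N$ and $h=Gv$, with $A$ and $d$ as in the definition. Since $\|h\|^2\le9R^2n$, the blocks with $\|h_I\|^2>18R^2|I|/c$ contain fewer than $cn/2$ rows. Some other block therefore has $|A\cap I|\ge cn/(2k)$. Adding $d\,1_{A\cap I}$ lowers $\Psi$ by at least $8\delta$, from a value of at most $\bar m+2\delta$. Rounding the block to $\mathcal Y_I$ costs at most $\delta$, so $v$ lies in some $\mathcal N_{I,y}$.

Take $K=K(\eta,R')$ from Lemma A.5. Let $E_I$ be the event that some $\mathcal N_{I,y}$ contains an $\eta$-separated set of at least $e^{K|I|}$ points. Condition on the rows outside $I$, and on $E_I$ choose one such $y$. Lemma A.5 gives, with conditional probability $1-o(1)$, a point $v\in\mathcal N_{I,y}$ with $\|G_Iv-y\|\le\eta\sqrt{|I|}$. For this point, $\Psi(Gv)\le\bar m-4\delta$. The minimum is that small with probability $o(1)$, so $\mathbb P(E_I)\to0$.

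Thus w.h.p. $\mathcal N$ is covered by $k\exp\{2n(K+\log(1+2R'/\eta))/k\}$ balls. Neither $K$ nor $R'$ depends on $k$, so a large $k$ gives the result. ∎

**Lemma A.7.** *Let $k\in\{1,2\}$, $\liminf|J|/n>0$ and $\eta>0$. There are $\eta',a>0$ with the following property. Let $\mathcal N(G)$ be a subset of the ball of radius $R$ in $\mathbb R^{p\times k}$, with $\mathcal N(GO)=O^T\mathcal N(G)$ for all rotations $O$. If w.h.p. it is covered by $e^{an}$ balls of radius $\eta'$, then w.h.p.*
$$W_2\big(\mu_J(v),N(0,v^Tv)\big)\le\eta\quad\text{for all }v\in\mathcal N(G).$$

*Proof.* The displayed distance $\chi(v)$ is a $C$-Lipschitz function of $v$. For fixed bounded $v$ and a Haar rotation $O$, we have $\mathbb E\chi(O^Tv)\to0$ uniformly in $v$. This is because $\sqrt p$ times a uniform orthonormal $k$-frame can be coupled to within $o(\sqrt p)$ of a Gaussian matrix. Concentration on $SO(p)$ gives $\mathbb P(\chi(O^Tv)>\eta/2)\le e^{-2an}$ for some $a>0$.

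Replace $G$ by $GO$, which has the same law. Take $\eta'=\eta/(2C)$ and apply a union bound to the rotated centers. ∎

### A.5 Completion of the Proof

Fix $R$ from Lemma A.4. Define the admissible functions
$$\Psi_s(h)=\inf_\gamma F_s(\epsilon-h-Z\gamma),\qquad\bar\Psi_s(h)=\inf_{b\in\mathcal S_R}\Psi_s(Xb+h),$$
and let $\hat m_s=\min_{\|v\|\le R}\bar\Psi_s(Gv)$. Constants below are uniform in $s\in[s_0,s_1]$.

*Step 1: a deterministic scale.* By A2, $\log(1+\rho(t/s))$ is Lipschitz in $\log s$, uniformly in $t$. So for each $\delta>0$ there is a finite grid in $[s_0,s_1]$ whose point $s$ nearest to $\hat s$ satisfies, w.h.p.,
$$\Psi_s(X\Delta)\le\min\Big\{\inf_v\Psi_s(Xv),\ L\Big\}+\delta/2.\tag{5}$$
We may therefore argue for each fixed $s$.

*Step 2: an upper bound for the optimum.* By rotation invariance, $\hat m_s$ is attained w.h.p. at some $v$ with $\|v\|_\infty\le C\sqrt{\log n/n}\le\tau$. Setting $v$ to zero on the support of any $b\in\mathcal S_R$ moves it by $o(1)$. Proposition A.1 on the ball of radius $2R$ now gives
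$$\inf_v\Psi_s(Xv)\le\hat m_s+o_p(1).\tag{6}$$

*Step 3: a margin for non-Gaussian vectors.* Suppose $\bar\Psi_s(Gv)<L'$. Choose $(b,\gamma)$ with value below $L'$ and within $c/n$ of the infimum. Lemma A.4(b) provides $c_*n$ residuals of moderate size. For small $c$, setting any of them to zero lowers $F_s$ by at least $2c/n$. Thus w.h.p. $\bar\Psi_s$ is $(c,M_*s_1)$-improvable at every such $Gv$.

Fix $\eta>0$, and call $v$ *bad* if $W_2(\mu_J(v),N(0,\|v\|^2))>\eta$. Apply Proposition A.6 and Lemma A.7 conditionally on $(\epsilon,X)$. They give $\delta\in(0,L'-L)$ such that w.h.p. every bad $v$ with $\|v\|\le R$ has $\bar\Psi_s(Gv)>\min(\hat m_s,L)+\delta$. By Proposition A.1,
$$\inf\{\Psi_s(Xv):\|v\|\le R,\ v^\flat\text{ bad}\}\ge\min(\hat m_s,L)+\delta-o_p(1).$$
Together with (5) and (6), this shows that $\Delta^\flat$ is not bad, w.h.p. Finally,
$$W_1\big(\mu_J(\Delta),\mu_J(\Delta^\flat)\big)\le\frac{\sqrt p\,R^2}{|J|\,\tau}\to0,$$
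which proves (2).

*Step 4: single coordinates.* Assume A4. Adding $tX_j/\sqrt p$ to $\epsilon$ adds $t$ to $\sqrt p\,\Delta_j$. Given $X$, finite Fisher information bounds the resulting change in total variation by $C|t|\|X_j\|/\sqrt p$. Hence the distribution function of $\sqrt p\,\Delta_j$ is Lipschitz, and $\mathbb P(|\sqrt p\,\Delta_j|\le t)\le Ct$.

If $\hat r\le t/4$ and the distance in (2) is at most $t/4$, then at least half the coordinates in $J$ have $|\sqrt p\,\Delta_j|\le t$. So $\mathbb P(\hat r\le t/4)\le2Ct+o(1)$, that is, $1/\hat r=O_p(1)$.

The coordinates of $\Delta/\hat r$ in a group $J$ are exchangeable. The law of each $\sqrt p\,\Delta_j/\hat r$ is therefore the mean of $\mu_J(\Delta/\hat r)$, and (3) follows from (2). ∎

**Remark A.8.** Theorem 3.1 also holds for least trimmed squares that retains $\lfloor\alpha n\rfloor$ residuals, where $\kappa<\alpha<1$, $q=0$, and the entries and errors have no atoms. The optimal value is bounded, so all but an arbitrarily small fraction of the retained residuals are bounded. Lemma A.3(b) then bounds $\|\Delta\|$.

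W.h.p., the retained entries of $\epsilon-h$ are at most a constant $M$ whenever $|h|_n\le C$. We may thus replace $t^2$ by $\min(t^2,M^2)$, which makes a multiple of the criterion admissible. By Lemma A.2, a positive fraction of the retained residuals are bounded away from zero, which gives improvability. Steps 2–4 then apply, with no level $L$ needed.

## B Proofs of Theorem 3.2 and Corollary 3.3

Assume A1–A5, fix $s$, and write $F=F_s$. Let $F^T$ be the criterion with the bounded loss $\varrho(t)=\min(\rho(t/s),T)$. Define
$$\mathcal E(a)=\mathbb E_G\min_{\|v\|\le R}F^T(a-Gv),\qquad e=\mathbb E\min_{\|v\|\le R}F(\epsilon-Gv),\qquad m_*=\min(e,L).$$
Since $\rho$ is Lipschitz and $\mathbb E\rho(\epsilon_1/s)<\infty$,
$$\lim_{T\to\infty}\ \sup_n\ \mathbb E\sup_{\|v\|\le R}(F-F^T)(\epsilon-Gv)=0 .\tag{7}$$
With bounded differences, this shows that the minimum defining $e$ is $e+o_p(1)$. It is at least $\hat m_s$. So (5) and (6) give, w.h.p. at the grid point nearest to $\hat s$,
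$$F(\epsilon-X\Delta)\le m_*+3\delta/4.\tag{8}$$
The margins obtained below are uniform in $s$, and $\delta$ and the grid are chosen last.

### B.1 An Anderson Inequality for the Optimal Value

We use three results from Panchenko (2013). For independent samples $\sigma^l$ from a random measure $\langle\cdot\rangle$ on the unit sphere, put $R_{l,l'}=(\sigma^l)^T\sigma^{l'}$. The Ghirlanda–Guerra identities state that
$$l\,\mathbb E\langle fR_{1,l+1}^k\rangle=\mathbb E\langle f\rangle\,\mathbb E\langle R_{1,2}^k\rangle+\sum_{j=2}^l\mathbb E\langle fR_{1,j}^k\rangle$$
for all $k,l$ and all bounded functions $f$ of the overlaps of the first $l$ samples.

**(P1)** Add $n^{3/8}\sum_{k\ge1}2^{-k}x_kg_k(\sigma)$ to a random Hamiltonian, where the $g_k$ are independent Gaussian fields with covariances $R_{1,2}^k$. Suppose the log partition function has $L^1$ fluctuations $O(\sqrt n)$, uniformly in $x\in[0,3]^{\mathbb N}$. Then the absolute error in each identity tends to zero on average over i.i.d. uniform $x_k\in[1,2]$. This is Theorem 3.2 there. It is stated for the cube, but uses only that configurations have equal norm; see Chen (2013) for the sphere.

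**(P2)** If a limit of overlap arrays satisfies the identities, its off-diagonal part is a limit in law of overlap arrays of finite Ruelle cascades with levels $0\le q_0<\dots<q_k\le1$ (Theorems 2.13–2.17).

**(P3)** Consider such a cascade, with parameters $\zeta_l\in(0,1)$. Let $g$ be the Gaussian field whose covariance is the overlap, completed to unit variance by independent noise that is averaged inside $\langle\cdot\rangle$. Let $\phi_v$ be the $N(0,v)$ density. For $U$ bounded above and away from zero, Theorem 2.9 gives
$$\mathbb E\log\langle U(t-rg)\rangle=\big((\log U_0)*\phi_{r^2q_0}\big)(t),$$
where $U_k=U*\phi_{r^2(1-q_k)}$ and $U_{l-1}=\big(U_l^{\zeta_l}*\phi_{r^2(q_l-q_{l-1})}\big)^{1/\zeta_l}$.

**Lemma B.1.** *For fixed $T$, we have $\mathcal E(a)\le\mathcal E(a')+o(1)$, uniformly over vectors with $|a_i|\le|a_i'|$ for all $i$.*

*Proof.* By Gaussian concentration and a finite grid of radii, it suffices to treat the minimum over a sphere $\|v\|=r$. Let
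$$\mathcal Z(a)=\int\exp\{-\lambda nF^T(a-rG\sigma)\}\,d\sigma,$$
with the uniform probability measure on the unit sphere. A cap of radius $\theta$ has measure at least $(\theta/3)^p$. Hence $-\mathbb E\log\mathcal Z(a)/(\lambda n)$ is within $C\theta+\lambda^{-1}\log(3/\theta)$ of the expected minimum. It therefore suffices to show, for fixed $\lambda$, that
$$\mathbb E\log\mathcal Z(a')\le\mathbb E\log\mathcal Z(a)+o(n).$$
Adding the perturbation in (P1) changes each side by $O(n^{3/4})$.

Change $a_i$ to $a_i'$ one index at a time. Let $\langle\cdot\rangle$ be the perturbed Gibbs measure with row $i$ deleted, and let $U=e^{-\lambda\varrho}$. The $i$-th increment is the average over $x$ of $\varphi(a_i')-\varphi(a_i)$, where
$$\varphi(t)=\mathbb E\log\langle U(t-r\,g^T\sigma)\rangle$$
and $g$ is an independent standard Gaussian vector. We claim that all the increments are at most $o(1)$, uniformly.

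Otherwise they exceed some $c>0$ along a sequence of choices of $n,a,a',i$. The hypothesis of (P1) holds, by bounded differences in the rows and Gaussian concentration in the perturbation. Since $\varphi$ is bounded, we can choose deterministic $x=x^{(n)}$ for which the increments exceed $c/2$ and the errors in the identities vanish for all monomials $f$. Pass to a subsequence on which the overlap arrays converge in law. The limit satisfies the identities.

The function $U$ is Lipschitz and takes values in $[e^{-\lambda T},1]$. Approximate the logarithm on this interval by polynomials. Each moment $\mathbb E\langle U(t-rg^T\sigma)\rangle^l$ is the expectation of a bounded function of the off-diagonal overlaps of $l$ samples, and these functions are equicontinuous as $t$ varies. By (P2), $\varphi$ converges uniformly to a limit of functions of the form in (P3).

Now $U$ is even and nonincreasing on $[0,\infty)$. Gaussian convolution, positive powers and the logarithm all preserve this property. So the limit has it too, which contradicts $\varphi(a_i')-\varphi(a_i)>c/2$. ∎

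**Lemma B.2.** *For all $c_1,C_1>0$ there are $c,T>0$ such that, for large $n$,*
$$\mathbb E\,\mathcal E(\epsilon-h)\ge m_*+c$$
*for every deterministic $h$ with $|h|_n\le C_1$ and $\#\{i:|h_i|\ge c_1\}\ge c_1n$.*

*Proof.* Put $a'=\epsilon-h$. Given a small $\pi_0>0$, choose $0<t_1<t_2$ so that w.h.p. $|a_i'|\in[t_1,t_2]$ for all but $\pi_0n$ indices. Call these indices *regular*. For $\lambda\in(0,1/2)$, let $a_i''=(1-\lambda)a_i'$ at regular indices and $a_i''=a_i'$ elsewhere.

*The vector $a''$ still dominates $\epsilon$.* Let $H$ be the distribution function of $|\epsilon_1|$. Let $H'$ and $H''$ be the average distribution functions of the $|a_i'|$ and the $|a_i''|$. By A5, $\mathbb P(|\epsilon_1-x|\le t)$ is strictly decreasing in $|x|$ for $t>0$. Hence
$$H'(t)\le H(t)-c_1\{H(t)-\mathbb P(|\epsilon_1-c_1|\le t)\},$$
and the subtracted term is continuous and positive on $(0,\infty)$.

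Outside $[t_1/2,t_2]$ we have $H''=H'$. Inside, $H''(t)\le H'(t/(1-\lambda))$. So $H''\le H$ for some small $\lambda$ that does not depend on $h$, $n$ or $T$.

The empirical distribution functions are uniformly within $o_p(1)$ of their means. After reordering, therefore, $|\epsilon_i|\le|a_i''|$ at all but $o_p(n)$ indices. The function $\mathcal E$ is permutation invariant, and one coordinate changes it by at most $T/n$. Lemma B.1 gives
$$\mathbb E\,\mathcal E(\epsilon)\le\mathbb E\,\mathcal E(a'')+o(1).\tag{9}$$

*The vector $a''$ is easier to fit than $a'$.* If $\mathbb E\,\mathcal E(a')>(L+L')/2$, there is nothing to prove. Otherwise, bounded differences show that the minimizer $v$ for $a'$ has value at most $L'$ w.h.p. Put $r=a'-Gv$.

The proof of Lemma A.4(b) applies to $r$ and $F^T$ when $T\ge\rho(M_*)$, and by continuity of $\rho$ we may take $M_*<t_*$. Thus $c_*n$ indices satisfy $\varrho((1-\lambda)r_i)\le\varrho(r_i)-c'\lambda$, with $c'>0$ independent of $\pi_0$, $\lambda$ and $T$.

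Now use the fit $(1-\lambda)v$ for $a''$. At regular indices the residual is $(1-\lambda)r_i$, so the loss does not increase. At the others it is $r_i+\lambda(Gv)_i$, at a total cost of at most $3R\lambda\sqrt{\pi_0}$. The net gain is at least
$$\lambda\{(c_*-\pi_0)c'-3R\sqrt{\pi_0}\}=:c_2\lambda,$$
which is positive for small $\pi_0$. Hence $\mathbb E\,\mathcal E(a'')\le\mathbb E\,\mathcal E(a')-c_2\lambda+o(1)$.

Combine this with (9), and use (7) to choose $T$ with $\mathbb E\,\mathcal E(\epsilon)\ge e-c_2\lambda/2$. ∎

### B.2 Proof of Parts (i) and (iii)

Fix $\eta>0$. By Proposition A.1(a) and Lemma A.3(a), w.h.p. all vectors $h=Xb$ with $b\in\mathcal S_R$ and $\|b\|\ge\eta$ satisfy the hypotheses of Lemma B.2, with common constants. Condition on $X$. Bounded differences and a union bound over cells give
$$\inf_{b\in\mathcal S_R,\ \|b\|\ge\eta}\ \min_{\|v\|\le R}F^T(\epsilon-Xb-Gv)\ge m_*+c-o_p(1).$$
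Since $F\ge F^T$, Proposition A.1(b) gives the same lower bound for $F(\epsilon-Xv)$ on $\{\|v\|\le R,\ \|v^\sharp\|\ge\eta\}$. By (8) with $\delta<c$, w.h.p. $\Delta$ is not in this set. This proves (i).

For (iii), the Gaussian minimum over a sphere of fixed radius $r$ equals $e_n(r)+o_p(1)$. By rotation invariance, it is attained w.h.p. at a vector with $\|v\|_\infty\le\tau$. Proposition A.1 gives $F(\epsilon-X\Delta)\le e_n(r)+o_p(1)$.

Conversely, apply Proposition A.1 to finitely many thin spherical shells intersected with $\{\|v\|_\infty\le\tau\}$. The $e_n$ are uniformly Lipschitz, so with (i) we obtain $F(\epsilon-X\Delta)\ge e_n(\|\Delta\|)-o_p(1)$. The last assertion follows by compactness of $[0,R]$. ∎

### B.3 Proof of Part (ii)

The next lemma says that a typical Gaussian design favors no direction.

**Lemma B.3.** *For each $\eta>0$ there are $c,T>0$ such that, w.h.p. over $G$, every $w$ with $\|w\|\le R$ satisfies*
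$$\mathbb E_\epsilon\min\{F^T(\epsilon-Gv):\ \|v\|\le R,\ |v^Tw|\ge\eta\}\ge m_*+c/2 .$$

*Proof.* Take $\eta_0$ from Lemma A.3(a) applied to $G$. Let $\mathcal B_D$ be the set of $n\times D$ matrices $B$ such that $\|B\|_{\rm op}\le3\sqrt n$ and, for every unit $z$, at least $\eta_0n$ entries of $Bz$ exceed $\eta_0$ in modulus. W.h.p., $GQ\in\mathcal B_D$ for every $p\times D$ matrix $Q$ with orthonormal columns.

Lemma B.2 applies to $h=Bz$ whenever $B\in\mathcal B_D$ and $\eta/R\le\|z\|\le R$. Its constants $c,T$ do not depend on $D$. Put
$$t=c/8,\qquad C_2=\log(1+6R/t),\qquad\theta=t^2/(4C_2),$$
and fix $D_0$ with $\theta\sum_{D\le D_0}1/D>R^2$.

For $D\le D_0$ and $B\in\mathcal B_D$, define
$$\Phi_B(G)=\inf\ \mathbb E_\epsilon F^T\big(\epsilon-Bz(\epsilon)-Gu(\epsilon)\big).$$
The infimum is over measurable maps $z(\cdot)$ and $u(\cdot)$ satisfying
$$\eta/R\le\|z\|\le R,\qquad\|u\|\le R,\qquad\mathbb E_\epsilon uu^T\preceq(\theta/D)I .$$
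Dropping the last constraint, and using a finite net for $z$ with bounded differences, Lemma B.2 gives $\mathbb E\Phi_B\ge m_*+c-o(1)$.

The last constraint makes $\Phi_B$ a $\sqrt{\theta/(Dn)}$-Lipschitz function of $G$, because
$$\mathbb E_\epsilon\|(G-G')u\|^2\le(\theta/D)\|G-G'\|_F^2 .$$
Hence $\mathbb P(\Phi_B<\mathbb E\Phi_B-t)\le e^{-2C_2Dn}$. The set $\mathcal B_D$ has a $(t/R)\sqrt n$-net in operator norm of size at most $e^{C_2Dn}$. So w.h.p. $\Phi_B(G)\ge m_*+c/2$ for all $D\le D_0$ and all $B\in\mathcal B_D$.

Fix such a $G$, and any $w$ for which the constraint set in the statement is nonempty. Let $v(\epsilon)$ be a measurable minimizer. The eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ of $\mathbb E_\epsilon vv^T$ sum to at most $R^2$, so $\lambda_D\le\theta/D$ for some $D\le D_0$. Choose $Q$ with $D$ orthonormal columns whose span contains $w$ and the first $D-1$ eigenvectors. Then $z=Q^Tv$ and $u=v-Qz$ are feasible for $\Phi_{GQ}(G)$, and $GQz+Gu=Gv$. ∎

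Let $\epsilon'$ be an independent copy of $\epsilon$, and let $\Delta'$ be the estimation error obtained from $(X,\epsilon')$. We claim that for each group $J$,
$$W_2\Big(\mu_J\big((\Delta,\Delta')\big),\ N\big(0,\operatorname{diag}(\|\Delta\|^2,\|\Delta'\|^2)\big)\Big)\to0\quad\text{in probability}.\tag{10}$$

Fix grid points $s,s'$, and use primes for the second problem. Let
$$\mathcal N=\{v:\|v\|\le R,\ F(\epsilon-Gv)\le m_*+2\delta\},$$
and define $\mathcal N'$ likewise. Given $\eta$, take $c,T$ from Lemma B.3. Choose $\eta'\le\eta$ and $a<c^2/(16T^2)$ small enough for Lemma A.7 to apply to a product of two covers. By Lemma A.4(b) and Proposition A.6, for small $\delta<c/10$ each of $\mathcal N,\mathcal N'$ is covered w.h.p. by $e^{an}$ balls of radius $\eta'$.

By Lemma A.7, w.h.p. every $(v,v')\in\mathcal N\times\mathcal N'$ has empirical law within $\eta$ of the centered normal law whose covariance is its Gram matrix.

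It remains to bound $v^Tv'$. The centers $w$ of the cover of $\mathcal N'$ depend only on $(G,\epsilon')$. Apply bounded differences in $\epsilon$, conditionally on $(G,\epsilon')$. On the event of Lemma B.3, the minimum in that lemma is below $m_*+c/4$ with probability at most $e^{-nc^2/(8T^2)}$ for each center. So w.h.p. $|v^Tw|<\eta$ for all $v\in\mathcal N$ and all centers. Hence $|v^Tv'|\le(1+R)\eta$ on $\mathcal N\times\mathcal N'$.

Every such pair therefore has empirical law within $C\sqrt\eta$ of $N(0,\operatorname{diag}(\|v\|^2,\|v'\|^2))$. Let $B$ consist of the pairs that violate this bound and have norms at most $R$ and entries at most $\tau$ in modulus. Apply Proposition A.1 with $k=2$ to $B$ and
$$\Psi(h,h')=\max\{F(\epsilon-h)-m_*,\ F'(\epsilon'-h')-m_*'\}.$$
It gives $\inf_B\Psi(Xv,Xv')\ge2\delta-o_p(1)$. By (8) and part (i), the pair $(\Delta^\flat,\Delta'^\flat)$ has value at most $\delta$ w.h.p., so it lies outside $B$. Using (i) once more proves (10).

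Now let $J$ be the group that supports the contrast $a$, and put
$$u=\sqrt p\,\big(\Delta_J/\|\Delta\|,\ \Delta_J'/\|\Delta'\|\big).$$
The rows of $u$ are exchangeable, and $\|u\|^2\le2p$. By (10) and $1/\hat r=O_p(1)$, their empirical law tends to $N(0,I_2)$ in $W_2$, in mean square.

Match the rows optimally to an independent i.i.d. $N(0,I_2)$ sample, breaking ties uniformly. By exchangeability, the matched array $g$ still has i.i.d. normal rows. The difference $d=u-g$ has exchangeable rows with $\mathbb E\|d_j\|^2\to0$. Expanding the square gives
$$\mathbb E\|a^Td\|^2\le\Big(2+\big(\textstyle\sum_ja_j\big)^2\Big)\,\mathbb E\|d_j\|^2 .$$
So $a^Tu\Rightarrow N(0,I_2)$ when $\sum_ja_j$ is bounded. If the group law is symmetric, changing signs of the $a_j$ does not affect the law of $a^Tu$, and the signs can be chosen so that $|\sum_ja_j|\le1$.

The two components of $a^Tu$ are i.i.d. given $X$. Their conditional distribution function at $t$ therefore has mean tending to $\Phi(t)$ and second moment tending to $\Phi(t)^2$, where $\Phi$ is the standard normal distribution function. It converges to $\Phi(t)$ in probability, and monotonicity makes the convergence uniform in $t$. ∎

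### B.4 Proof of Corollary 3.3

Convergence in $W_1$ controls first absolute moments. So (2) with $J=J_0$, together with $1/\hat r=O_p(1)$, gives $\sqrt p\,\hat\sigma/\hat r\to1$ in probability. The three assertions now follow from (3), (2) and Theorem 3.2(i)–(ii), respectively. ∎
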